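\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rem}{\medskip\noindent\textbf{Remark: }}

\title{Every balanced graph property needs $n^{2-o(1)}$ queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a randomized algorithm that decides a balanced property of a
uniformly random $n$-vertex graph, with any constant advantage over guessing,
must read $n^{2-o(1)}$ pairs of vertices. The property need not be monotone.
The previous bounds were $\Omega(n)$ in general and, for monotone properties,
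$\Omega(n^{4/3})$ on random inputs and $\Omega(n^{3/2})$ in the worst case.
Our bound holds for $G(n,p)$ whenever $p$ and $1-p$ are $n^{-o(1)}$. It
therefore proves the Yao--Karp conjecture, up to a factor $n^{o(1)}$, for every
monotone property whose critical probability is in this range. In contrast, for
every small $\alpha>0$ we give a monotone property with critical probability
$\Theta(n^{-\alpha})$ that can be decided at criticality, without error, by
reading $n^{2-\alpha/3+o(1)}$ pairs on average.
\end{abstract}

\section{Results}

A graph on $V=\{1,\dots,n\}$ is a vector $x\in\{0,1\}^E$, where $E$ is the set
of pairs of vertices. A graph property is a function $f:\{0,1\}^E\to\{0,1\}$
that is unchanged by relabeling the vertices. Run a randomized algorithm on the
random graph $G(n,p)$, and let $\delta$ be the largest probability with which
any one pair is read. Since the algorithm can begin by relabeling the vertices
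at random, $\delta$ may as well be the expected fraction of pairs read. Can
$\delta$ be polynomially small for a balanced property, one that holds for half
of all graphs?

For general Boolean functions it can. Benjamini, Schramm and Wilson~\cite{BSW}
found balanced functions of $N$ bits with $\delta=N^{-1/2+o(1)}$, even with a
transitive symmetry group, and monotone ones with $\delta=N^{-1/3+o(1)}$. They
showed that both exponents are optimal. For balanced graph properties their
lower bounds give $\Omega(n)$ queries, and $\Omega(n^{4/3})$ in the monotone
case.

For graphs the question belongs to an old problem. A deterministic algorithm
for a nonconstant monotone property needs $\Omega(n^2)$ queries on its worst
input~\cite{RV}. The Yao--Karp conjecture (see~\cite{SaW,SuW}) says that
randomized algorithms do too. Work of Yao~\cite{Yao}, King~\cite{King},
Hajnal~\cite{Haj}, and Chakrabarti and Khot~\cite{CK} led to the exponent
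$4/3$, and Sun and Wang~\cite{SuW} have recently proved $\Omega(n^{3/2})$.
Two further bounds concern zero-error algorithms on $G(n,p)$ at the critical
probability, where $\Pr[f=1]=1/2$. For $p\le1/2$, Friedgut, Kahn and
Wigderson~\cite{FKW} proved $\Omega(\min\{n/p,\,n^2/\log n\})$, and O'Donnell,
Saks, Schramm and Servedio~\cite{OSSS} proved $\Omega(n^{4/3}p^{-1/3})$. Both
are weakest at $p=1/2$. Without monotonicity the conjecture is false: whether a
graph is a scorpion can be decided with $O(n)$ queries~\cite{BEL}. But
scorpions are exponentially rare.

We prove that the exponent on dense random graphs is $2$, with or without
monotonicity.

\begin{theorem}\label{thm:lower}
Suppose that $\min\{p,1-p\}=n^{-o(1)}$, and fix $\eps\in(0,1)$. Let the input
be $G(n,p)$, and let $f$ be any graph property. The following hold for large $n$.
\begin{enumerate}
\item If an algorithm has $\delta\le n^{-\eps}$, then
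\[
\Pr[\text{its output differs from $f$}]\ \ge\
\min\{\Pr[f=0],\Pr[f=1]\}-n^{-\eps/40}.
\]
\item If $\Var(f)\ge n^{-O(1)}$, then an algorithm that computes $f$ with
probability at least $2/3$ on every graph makes more than $n^{2-\eps}$ queries,
in expectation, on some graph.
\item If an algorithm relabels the vertices uniformly at random and then makes
at most $n^{2-\eps}$ queries, then with probability $1-n^{-\omega(1)}$ the
input $x$ satisfies $\max_e\Pr[\text{$e$ is read}\mid x]\le n^{-\eps/9}$.
\end{enumerate}
\end{theorem}

Thus the Yao--Karp conjecture holds up to a factor $n^{o(1)}$ for every
monotone property whose critical probability lies between $n^{-o(1)}$ and
$1-n^{-o(1)}$. By part 2, a property that admits a polynomial saving, as the
scorpion property does, must hold or fail for all but a superpolynomially small
fraction of graphs. By part 3, one cannot even locate a canonical vertex or
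edge of a random graph with $n^{2-\eps}$ queries, however it is defined.

We do not settle the conjecture for the remaining critical probabilities. In
fact part 1 is false when $p$ is an arbitrarily small negative power of $n$,
even for monotone properties and algorithms that never err:

\begin{theorem}\label{thm:upper}
For every $\alpha\in(0,1/7)$ there is a monotone graph property with critical
probability $p=\Theta(n^{-\alpha})$, and an algorithm that computes it
correctly on every graph and has $\delta=O(p^{1/3}\log^3n)$ on $G(n,p)$.
\end{theorem}

So the critical random graph, which is the hard input in~\cite{FKW,OSSS} and
here, is not hard enough to prove the conjecture in full. We prove
Theorem~\ref{thm:lower} in Section~\ref{sec:lower} and Theorem~\ref{thm:upper}
in Section~\ref{sec:upper}.

\section{Lower bound for dense random graphs}\label{sec:lower}

The algorithms of~\cite{BSW} succeed because a bit points to the next bit to be
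read, so that two runs that meet by chance stay together. In a dense random
graph a few edges cannot point to a vertex. The difficulty is to show that weak
hints cannot accumulate over many adaptive queries.

We consider an observer who sees part of the input, but not the algorithm's
coins, and who tries to name $k$ disjoint pairs that will all be read. Symmetry
shows that the observer fails when shown only the edges at a few vertices. We
then show that an observer who fails still fails after the hidden part of the
input shrinks by a factor $n^\beta$. After a bounded number of such steps,
nothing is hidden.

\subsection{Notation}

All statements concern a sequence of algorithms with $n\to\infty$. Parameters
such as $j,k,q$ are fixed, and the $o(1)$ terms may depend on them. A quantity
is \emph{negligible} if it is $n^{-\omega(1)}$. Let
$\lambda=1/\min\{p,1-p\}=n^{o(1)}$.

We assume that no query is repeated. Let $e_t$ be the $t$th query, $Q_t$ the
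set of pairs read by time $t$, and $Q$ the set of all pairs read. The
transcript consists of the coins, queries and answers. Given the transcript up
to any time, the unread bits have their original product distribution.

Put $\chi_e=(x_e-p)/\sqrt{p(1-p)}$, so that $\chi_e^2\le\lambda$. The products
$\chi_H=\prod_{e\in H}\chi_e$, for $H\subseteq E$, form an orthonormal basis.
We regard $H$ as a graph without isolated vertices, and write $\nu(H)$ for the
size of its largest matching. A $k$-matching is a set of $k$ disjoint pairs,
which need not be edges of $x$. For $D\subseteq V$, let $\st(D)$ be the set of
pairs that meet $D$.

For $R\subseteq E$ and a function $Z$ of the input and the coins, write
\[
Z_R=\E[Z\mid x_R],\qquad \delta(U\mid R)=\Pr[U\subseteq Q\mid x_R].
\]
The set $R$ will often be random, but always independent of the input and the
coins. These expressions are then computed for each value of $R$, and norms
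average over $R$ as well. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\|Z_R\|_q\le\|Z_{R'}\|_q\qquad\text{if }R\subseteq R'.
\end{equation}
Say that the algorithm is \emph{$a$-spread given $R$} if, for all fixed $k$
and $q$,
\[
\max_U\|\delta(U\mid R)\|_q\le n^{-ak+o(1)},
\]
where $U$ ranges over $k$-matchings. There are at most $n^{2k}$ of these, and
$q$ is arbitrary, so this implies
\begin{equation}\label{eq:max}
\E\max_U\delta(U\mid R)\le n^{-ak+o(1)}.
\end{equation}
Finally, if $0\le X\le1$ and $X=X_1+X_2$, then $X\le|X_1|+\min\{1,|X_2|\}$.
Hence for $q\ge2$,
\begin{equation}\label{eq:split}
\|X\|_q\le\|X_1\|_q+(\E X_2^2)^{1/q}.
\end{equation}

\subsection{An observer who sees a few stars}

The next lemma is our only use of the symmetric group.

\begin{lemma}\label{lem:few}
Suppose that the algorithm relabels the vertices uniformly at random and makes
at most $n^{2-\eps}$ queries. For fixed $j,k,q$, uniformly over $k$-matchings
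$U$ and sets $D$ of at most $j$ vertices,
\[
\|\delta(U\mid\st(D))\|_q\le n^{-\eps k/2+o(1)}.
\]
\end{lemma}

\begin{proof}
Let $d=\lceil n^{1-\eps/2}\rceil$. For $u\ne v$, let $\tau(u,v)$ be the first
time $t$ at which either $Q_t$ contains $d$ pairs at $u$, or $e_t=uv$ and $Q_t$
contains at most $d$ pairs at $v$. For each $v$, at most $3d$ vertices $u$ have
$\tau(u,v)<\infty$. If $uv$ is read, then $\tau(u,v)$ or $\tau(v,u)$ is finite.
So if $U\subseteq Q$, the pairs of $U$ can be ordered and oriented as
$u_1v_1,\dots,u_kv_k$ so that $\mathcal A_k$ occurs, where
\[
\mathcal A_i=\{\tau(u_1,v_1)\le\dots\le\tau(u_i,v_i)<\infty\}.
\]
Fix one of the $2^kk!$ choices. By~\eqref{eq:jensen} it suffices to show, by
induction on $i$, that
$\|\Pr[\mathcal A_i\mid x_{\st(D)}]\|_q\le n^{-\eps i/2+o(1)}$ for every
bounded set $D$ containing $u_1,v_1,\dots,u_i,v_i$. This is trivial for $i=0$.

Let $u=u_i$ and $D'=D\setminus\{u\}$, and condition on $x_{\st(D')}$. Divide
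$V\setminus D'$ into classes according to neighborhoods in $D'$. Except with
negligible probability, each class has at least
$n\lambda^{-|D|}/2=n^{1-o(1)}$ vertices; assume that this is so. Permutations
within classes preserve the conditional law of the run. Hence replacing $u$ by
any vertex of its class does not change the conditional probability of
$\mathcal A_i$. Summing over the class gives
\begin{equation}\label{eq:class}
\Pr[\mathcal A_i\mid x_{\st(D')}]\le
\frac{3d}{n^{1-o(1)}}\Pr[\mathcal A_{i-1}\mid x_{\st(D')}].
\end{equation}

It remains to reveal the pairs at $u$. Remove $u$ from its class. By the same
symmetry, $\Pr[\mathcal A_i\mid x_{\st(D)}]$ depends on the newly revealed bits
only through the numbers $n_X$ of neighbors of $u$ in each class $X$. Generate
these bits from a deck of $|X|$ independent bits for each class, dealing the
next card whenever a pair between $u$ and $X$ is read. Then $n_X$ is the sum of
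the deck, while $\mathcal A_i$ depends on each deck only through its first $d$
cards. Let $n'_X$ be the sum of these cards. Conditioning on the numbers $n_X$
multiplies the law of these cards by
\[
\ell=\prod_X\frac{\Pr[\Bin(|X|-d,p)=n_X-n'_X]}{\Pr[\Bin(|X|,p)=n_X]}.
\]
Except with negligible probability, each $n_X$ is within $\log n$ standard
deviations of its mean and $|n'_X-pd|\le\sqrt d\log n$. The standardized
deviations in the numerator and denominator then differ by at most
$n^{-\eps/4+o(1)}$, and Stirling's formula gives $\ell=1+o(1)$. Therefore
\[
\Pr[\mathcal A_i\mid x_{\st(D)}]\le2\Pr[\mathcal A_i\mid x_{\st(D')}]
+\Pr[\ell>2\mid x_{\st(D')},(n_X)],
\]
and the last term has negligible $L^q$ norm. Together with~\eqref{eq:class},
this completes the induction.
\end{proof}

\subsection{An observer who sees many stars}

From now on the algorithm satisfies the conclusion of Lemma~\ref{lem:few}, and
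\[
a=\eps/8,\qquad\beta=a/32.
\]
A random vertex set is \emph{sparse} if it contains each vertex independently
with the same probability, which is at most $n^{-\kappa}$ for some fixed
$\kappa>0$. Call a random set $R\subseteq E$ \emph{safe} if the algorithm is
$a$-spread given $R\cup\st(A)$ for every sparse $A$ independent of $R$.
By~\eqref{eq:jensen}, the estimates are then uniform in $A$ for each $\kappa$.
A union of two independent sparse sets is sparse, so if $R$ is safe then so is
$R\cup\st(A)$.

To show that $\emptyset$ is safe we need a moment inequality of a kind known
for $U$-statistics~\cite{GLZ} and in global hypercontractivity~\cite{KLLM}. We
include a proof. Let $y_1,\dots,y_s$ be independent, let $\E_i$ average over
$y_i$, and let $L_D=\prod_{i\in D}(I-\E_i)$. A function $h$ of these variables
is the sum of its orthogonal components $h^S=L_S\,\E[h\mid y_S]$.

\begin{lemma}\label{lem:moment}
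Let $0\le h\le1$, let $q$ be even, and let $\mathcal S$ be a family of sets of
size at most $j$. Then
\[
\E\Bigl(\sum_{S\in\mathcal S}h^S\Bigr)^q\le
C_{j,q}\sum_{|D|\le j}\ \sum_{D'\subseteq D}\E\bigl[\E[h\mid y_{D'}]^{q/2}\bigr].
\]
\end{lemma}

\begin{proof}
Let $\sigma=2^{-q/2}$ and $Tg=\sum_S\sigma^{|S|}g^S$. We claim that for $g$
with values in a Hilbert space,
\begin{equation}\label{eq:global}
\E|Tg|^q\le\sum_D\E\Bigl[\E\bigl[|L_Dg|^2\mid y_D\bigr]^{q/2}\Bigr].
\end{equation}
For $s=1$ write $g=b+\xi$ with $b$ constant and $\E\xi=0$. Expand
$|b+\sigma\xi|^q$ in powers of $\sigma$. The linear term has mean zero, and for
$l\ge2$ the coefficient of $\sigma^l$ is at most
$\binom ql(|b|^{q-2}|\xi|^2+|\xi|^q)$. Thus
\[
\E|b+\sigma\xi|^q\le|b|^q+|b|^{q-2}\E|\xi|^2+\E|\xi|^q
\le(\E|g|^2)^{q/2}+\E|\xi|^q.
\]
For general $s$, apply this in the variable $y_s$. In the first resulting term,
apply induction to $g$, regarded as taking values in the Hilbert space of
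functions of $y_s$. In the second, apply it to $L_{\{s\}}g$ for each fixed
$y_s$. These give the terms of~\eqref{eq:global} with $s\notin D$ and $s\in D$
respectively.

Now take $g=\sum_{S\in\mathcal S}\sigma^{-|S|}h^S$. Then $L_Dg=0$ for $|D|>j$.
The components $h^S$ with $S\supseteq D$ remain orthogonal given $y_D$, so
\[
\E[(L_Dg)^2\mid y_D]\le\sigma^{-2j}\,\E[(L_Dh)^2\mid y_D]
\le\sigma^{-2j}2^j\sum_{D'\subseteq D}\E[h\mid y_{D'}].
\]
For the last step, expand $L_D$ and use $0\le h\le1$.
\end{proof}

\begin{lemma}\label{lem:many}
The empty set is safe.
\end{lemma}

\begin{proof}
Fix a $k$-matching $U$, and let $Z=\Pr[U\subseteq Q\mid x]$. Let $B$ contain
each vertex independently with probability $\rho=n^{-\kappa/2}$, and let $A$
contain each vertex of $B$ independently with probability $\rho$. Write $E(B)$
for the set of pairs inside $B$.

We first show that for bounded $D$ and every fixed $q$,
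\begin{equation}\label{eq:induced}
\|Z_{\st(D)\cup E(B)}\|_q\le n^{-2ak+o(1)}.
\end{equation}
Condition on $x_{\st(D)}$ and expand $Z$ in the remaining bits. The squared
coefficients sum to at most $Z_{\st(D)}$, and $Z_{\st(D)\cup E(B)}$ consists of
the terms with $H\subseteq E(B)$. The terms in which $H$ has more than $j$
vertices have expected total weight at most $\rho^j$. The others form a
polynomial of degree at most $j^2$. By hypercontractivity, a polynomial $g$ of
degree $l$ satisfies $\|g\|_q\le(q\lambda)^{l/2}\|g\|_2$
\cite[Chapter~10]{OD}. Lemma~\ref{lem:few} and~\eqref{eq:split} now bound the
left side of~\eqref{eq:induced} by $n^{-\eps k/4+o(1)}+\rho^{j/q}$, and we take
$j$ large.

Next condition on $B$ and $x_{E(B)}$. For $v\in B$, let $y_v$ consist of the
bits between $v$ and $V\setminus B$. These variables are independent, and
$h=Z_{\st(B)}$ is a function of them. For $D\subseteq B$ we have
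$\E[h\mid y_D]=Z_{\st(D)\cup E(B)}$. In particular,
\[
Z_{\st(A)\cup E(B)}=\sum_{S\subseteq A}h^S.
\]
Again the terms with $|S|>j$ have expected total weight at most $\rho^j$. By
Lemma~\ref{lem:moment} and~\eqref{eq:induced}, for every even $q'$ the sum of
the other terms has $L^{q'}$ norm at most $n^{j/q'-ak+o(1)}$. So for $q'\ge q$,
\[
\|Z_{\st(A)}\|_q\le n^{j/q'-ak+o(1)}+\rho^{j/q}.
\]
Choose $j$ large, and then $q'$ arbitrarily large.
\end{proof}

\subsection{A gap in the Fourier spectrum}

Schramm and Steif~\cite{SS} bounded the Fourier weight at each level by the
probability of reading a single bit. We need a bound in terms of the
probability of reading several bits together. We start with bounded degree,
using a level-by-level martingale argument like that of Girish, Tal and
Wu~\cite{GTW}.

\begin{lemma}\label{lem:mart}
Fix $l\ge1$. Uniformly over all randomized algorithms and all real coefficients
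$b_U$, indexed by sets of $l$ pairs,
\[
\E\Bigl(\sum_{U\subseteq Q}b_U\chi_U\Bigr)^2\le
\sum_Ub_U^2\bigl(n^{o(1)}\Pr[U\subseteq Q]+n^{-\omega(1)}\bigr).
\]
\end{lemma}

\begin{proof}
Assume $\sum b_U^2=1$. For a set $W$ of at most $l$ pairs, let
\[
S_W(t)=\sum_Ub_U\chi_{U\setminus W},\qquad V_W(t)=\sum_Ub_U^2,
\]
with both sums over $U\supseteq W$ such that $U\setminus W\subseteq Q_t$. These
quantities are bounded by $n^{O(1)}$. For $|W|<l$ we have
\[
S_W(t)=\sum_s\chi_{e_s}S_{W\cup\{e_s\}}(s-1),\qquad
V_W(t)=\sum_sV_{W\cup\{e_s\}}(s-1),
\]
with both sums over $s\le t$ such that $e_s\notin W$. Let
$B_W(t)=\sum_sS_{W\cup\{e_s\}}(s-1)^2$, over the same range. By Hoeffding's
lemma, $\exp(\theta S_W-\theta^2\lambda B_W/2)$ is a supermartingale for every
real $\theta$. Hence for $v>0$,
\[
\Pr\bigl[S_W(t)^2\ge\lambda v\log^2n\text{ and }B_W(t)\le v
\text{ for some }t\bigr]\le2e^{-(\log^2n)/2}.
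\]
Take a union bound over $W$, and over powers of two $v$ between
$v_0=n^{-\log n}$ and $n^{O(1)}$. Except with negligible probability,
$S_W(t)^2\le L(B_W(t)+v_0)$ for all $|W|<l$ and all $t$, where
$L=2\lambda\log^2n$. Since $S_W^2=V_W$ when $|W|=l$, downward induction gives
$S_W(t)^2\le L^{l-|W|}V_W(t)+n^{O(1)}v_0$. Put $W=\emptyset$ and take
expectations.
\end{proof}

To reach degrees that are a power of $n$, we color the vertices independently
and uniformly with $K$ colors, as in color-coding~\cite{AYZ}. The \emph{type}
of a pair is the set of colors of its endpoints, and $\type(H)$ is the set of
types occurring in $H$. The \emph{$k$-test} examines a set $P$ of types as
follows. It goes through all types in a fixed order. It skips any type that
meets a type already chosen, and otherwise asks whether the type is in $P$,
choosing it if so. It accepts as soon as it has chosen $k$ types, and rejects
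if it reaches the end first.

Each outcome of the test is a condition of the form
\begin{equation}\label{eq:leaf}
M\subseteq P,\qquad\Phi\cap P=\emptyset,
\end{equation}
where $M$ is the set of chosen types. Since $M$ determines $\Phi$, there are at
most $(K^2+1)^k$ outcomes. In an accepting outcome, $M$ consists of $k$
disjoint types. In a rejecting outcome, $M$ uses fewer than $2k$ colors, and
$\Phi$ contains every type avoiding these colors. In particular, the test
accepts if $P$ contains $2k$ disjoint types.

\begin{lemma}\label{lem:gap}
Let $R$ be safe, let $Z\in[0,1]$ be determined by the transcript, and let
$Y=\E[Z\mid x]$. Given $R$ and $x_R$, write
$Y=\sum_{H\subseteq E\setminus R}\widehat Y(H)\chi_H$. Let
$m=n^\beta\log^2n$. For fixed $k\ge2$ and large $n$,
\[
\E\sum_{|H|\le m,\ \nu(H)\ge2k}\widehat Y(H)^2\le n^{3-ak/4}.
\]
\end{lemma}

\begin{proof}
Use $K=\lceil4m^2\rceil$ colors, and call $H$ rainbow if its vertices have
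distinct colors. Let $F$ be the part of the expansion of $Y$ supported on
rainbow graphs with $\nu(H)\ge2k$. A graph with at most $m$ edges is rainbow
with probability at least $1/2$. So the expectation in the lemma is at most
$2\E F^2=2\E[FZ]$.

We follow each $H$ until the part of it that has been read contains a large
matching. For a function $\psi$ on sets of types, define
\[
F_t^\psi=\sum_H\psi\bigl(\type(H\cap Q_t)\bigr)\widehat F(H)\chi_H.
\]
Let $\phi(P)$ indicate that the $k$-test accepts $P$. Then $F_0^\phi=0$, and
$\phi(\type(H))=1$ whenever $\widehat F(H)\ne0$. Conditioning on the final
transcript, $R$, $x_R$ and the coloring kills all terms with
$H\not\subseteq Q$. Thus $\E[FZ]=\E[F^\phi_{|E|}Z]$.

If $e_t\notin R$ has type $c$, then
\[
F_t^\phi-F_{t-1}^\phi=(I-\E_{e_t})F_{t-1}^{\psi_c},\qquad
\psi_c(P)=\phi(P\cup\{c\})-\phi(P),
\]
where $\E_{e_t}$ averages over the bit about to be read. If $e_t\in R$, or the
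algorithm has stopped, the difference is zero. Consequently
\begin{equation}\label{eq:telescope}
\E[FZ]\le2\sum_{t<|E|}\sum_c\E|F_t^{\psi_c}|.
\end{equation}
Now $\psi_c(P)$ is nonzero only when the test accepts one of $P$ and
$P\cup\{c\}$ and rejects the other. Split according to the two outcomes. This
writes $\psi_c$ as a signed sum of at most $2(K^2+1)^{2k}$ indicators of
conditions~\eqref{eq:leaf}. In each of them, $M$ and $\Phi$ are disjoint and
\begin{itemize}
\item $|M|\le2k$, and $M$ contains $k-1$ disjoint types;
\item $\Phi$ contains every type avoiding some set $C$ of at most $2k$ colors.
\end{itemize}
We claim that every such indicator $\psi$ satisfies, uniformly,
\begin{equation}\label{eq:oneleaf}
\E|F_t^\psi|\le n^{-a(k-1)/2+o(1)}.
\end{equation}

Condition on $R$ and the coloring. Let $E^+$ and $E^-$ be the pairs outside $R$
with types in $M$ and $\Phi$ respectively, and let
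$E^0=E\setminus(E^+\cup E^-)$. Let $U$ range over subsets of $E^+$ having
exactly one pair of each type in $M$, and put
\[
F_U=\sum_{H\supseteq U}\widehat F(H)\chi_{H\setminus U}.
\]
A rainbow graph has at most one edge of each type. So it contains at most one
such $U$, and $F_U$ does not depend on $x_{E^+}$. Obtain $x'$ from $x$ by
resampling the bits of $Q_t\cap E^-$. Then $F_t^\psi$ is the average over this
resampling of
\[
X=\sum_{U\subseteq Q_t}F_U(x')\chi_U(x),
\]
and hence $\E|F_t^\psi|\le\E|X|$.

Given $x_{E^0}$, $x_{E^+}$ and the transcript up to time $t$, each bit of
$x'_{E^-}$ is either unread or resampled. Therefore $x'_{E^-}$ has the original
product distribution and is independent of those data. It follows that
$\E\sum_UF_U(x')^2\le1$. It also follows that if we condition on $x_{E^0}$ and
$x'_{E^-}$, then the coefficients $F_U(x')$ become constants, while $x_{E^+}$
and the run up to time $t$ have the same joint law as when we condition on
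$x_{E^0}$ alone. This run is a randomized algorithm reading $x_{E^+}$, so
Lemma~\ref{lem:mart} applies. Removing the conditioning and using
Cauchy--Schwarz, we get
\[
\E|X|\le\Bigl(n^{o(1)}\,\E\max_U\delta(U\mid E^0)+n^{-\omega(1)}\Bigr)^{1/2}.
\]
Every $U$ contains a $(k-1)$-matching. Moreover $E^0\subseteq R\cup\st(A)$,
where $A$ is the set of vertices with colors in $C$, which is sparse. Since $R$
is safe, \eqref{eq:jensen} and~\eqref{eq:max} give~\eqref{eq:oneleaf}.

As $K=n^{2\beta+o(1)}$, the right side of~\eqref{eq:telescope} is at most
\[
n^{2+(8k+4)\beta-a(k-1)/2+o(1)}=n^{2+5a/8-ak/4+o(1)}.\qedhere
\]
\end{proof}

\subsection{An observer who sees everything}

The essential point of the next lemma is that the exponent $a$ does not
deteriorate.

\begin{lemma}\label{lem:step}
Let $R$ be safe, and form $R'$ by adding each pair to $R$ independently with
probability $1-n^{-\beta}$. Then $R'$ is safe.
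\end{lemma}

\begin{proof}
Since we may replace $R$ by $R\cup\st(A)$ for a sparse $A$, it suffices to show
that the algorithm is $a$-spread given $R'$. Fix $q\ge2$ and a $k_0$-matching
$U$, and let $Y=\Pr[U\subseteq Q\mid x]$. Expand $Y$ as in
Lemma~\ref{lem:gap}. Then $Y_{R'}$ consists of the terms with $H\subseteq R'$.
A graph with more than $m$ edges outside $R$ lies in $R'$ with probability at
most $e^{-\log^2n}$. So for any fixed $k\ge2$, the expected weight of $Y_{R'}$
on graphs with $\nu(H)\ge2k$ is at most $2n^{3-ak/4}$.

Take a new coloring with $K=\lceil n^\eta\rceil$ colors, and group the terms of
$Y_{R'}$ by the outcome of the $2k$-test on $\type(H)$. The accepted graphs
have $\nu(H)\ge2k$. The terms belonging to a rejecting outcome $(M,\Phi)$ sum to
\[
\prod_{c\in M}(I-\E_c)\ \E_\Phi Y_{R'},
\]
where $\E_c$ and $\E_\Phi$ average over the bits outside $R$ of the indicated
types. Now $\E_\Phi Y_{R'}=Y_{R''}$ for a set $R''\subseteq R\cup\st(A)$, where
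$A$ is the sparse set of vertices whose colors occur in $M$. Since $R$ is safe,
the displayed function has $L^q$ norm at most $2^{2k}n^{-ak_0+o(1)}$. There are
at most $(K^2+1)^{2k}$ outcomes, so~\eqref{eq:split} gives
\[
\|Y_{R'}\|_q\le n^{4k\eta-ak_0+o(1)}+\bigl(2n^{3-ak/4}\bigr)^{1/q}.
\]
Choose $k$ so large that the second term is less than $n^{-ak_0}$, and then let
$\eta>0$ be arbitrarily small.
\end{proof}

Start from $R_0=\emptyset$ and apply Lemma~\ref{lem:step}
$r=\lceil3/\beta\rceil$ times. This gives safe sets
$R_0\subseteq\dots\subseteq R_r$ with $\Pr[R_r\ne E]\le1/n$. Since $R_r$ is
independent of the input, for every fixed $q$ we obtain
\[
\max_e\|\Pr[e\in Q\mid x]\|_q\le n^{-\eps/8+o(1)}.
\]
Markov's inequality and a union bound give part 3 of Theorem~\ref{thm:lower}.

\begin{lemma}\label{lem:var}
If $Z\in[0,1]$ is the output and $Y=\E[Z\mid x]$, then
$\Var(Y)\le n^{-15a/16+o(1)}$.
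\end{lemma}

\begin{proof}
Condition on $R_i$ and $x_{R_i}$, expand $Y$ in the other bits, and let
$\delta_i=\max_e\delta(\{e\}\mid R_i)$. We recall the argument of Schramm and
Steif~\cite{SS}. Let $g$ be the part of $Y$ of degree $l\ge1$, and let
$\mathcal T$ be the transcript. Substituting the bits read into $g$ does not
change the coefficient of any $H$ of size $l$ disjoint from $Q$. Hence
$\E\Var(g\mid\mathcal T)\ge(1-l\delta_i)\|g\|_2^2$, and
\[
\|g\|_2^2=\E[gZ]\le\|\E[g\mid\mathcal T]\|_2\le\sqrt{l\delta_i}\,\|g\|_2.
\]
So the weight at level $l$ is at most $l\delta_i$. Removing the conditioning
and using~\eqref{eq:max},
\[
\E(Y_{R_{i+1}}-Y_{R_i})^2\le\E[\delta_i]\sum_{l\ge1}l(1-n^{-\beta})^l
\le n^{-a+2\beta+o(1)}.
\]
These $r$ increments and $Y-Y_{R_r}$ are orthogonal and sum to $Y-\E Y$, and
$\E(Y-Y_{R_r})^2\le1/n$.
\end{proof}

For part 1, precede the given algorithm by a random relabeling, and stop it
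after $n^{2-\eps/2}$ queries. This changes its error probability by at most
$n^{-\eps/2}$. Lemma~\ref{lem:var} applies with $a=\eps/16$, and the new error
probability is
\[
\E|f-Y|\ge\E|f-\E Y|-\sqrt{\Var(Y)}
\ge\min\{\Pr[f=0],\Pr[f=1]\}-n^{-15\eps/512+o(1)}.
\]
Since $15/512>1/40$, this proves part 1.

For part 2, suppose that the expected number of queries is at most
$n^{2-\eps}$ on every graph, and modify the algorithm in the same way. It is
then correct with probability $2/3-o(1)$ on every graph. So if changing $x_e$
changes $f(x)$, it reads $e$ on input $x$ with probability at least $1/4$. The
Poincar\'e inequality
$\Var(f)\le\sum_e\Pr[\text{changing $x_e$ changes $f$}]$ shows that such a pair
exists with probability at least $n^{-O(1)}$. This contradicts part 3, and
finishes the proof of Theorem~\ref{thm:lower}.

\rem The proof also applies to functions with no symmetry. Suppose that an
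algorithm on $N$ uniform bits reads each set of $k$ bits with probability at
most $N^{-ck+o(1)}$, for some $c>0$ and every fixed $k$. Place the bits on a
perfect matching of $2N$ vertices. A bounded number of stars then reveals a
bounded number of these bits, so the conclusion of Lemma~\ref{lem:few} holds
for some $\eps>0$. By Lemma~\ref{lem:var}, the algorithm has no constant
advantage for any balanced function. Thus it is unavoidable that the
algorithms of~\cite{BSW} read bits in correlated groups.

\section{Construction for sparser random graphs}\label{sec:upper}

As in the monotone construction of~\cite{BSW}, the saving comes from exploring
critical percolation clusters. Here the percolation takes place on the vertices
of highest degree. A graph has no time slice from which to start the
exploration. In its place we use the fact that the neighborhood of any one
vertex meets every set that dominates the graph.

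\subsection{The property}

Let $p_0=n^{-\alpha}$, and let $m_t(p)=n\Pr[\Bin(n-1,p)\ge t]$ be the expected
number of vertices of degree at least $t$. Suppose that $p=\Theta(p_0)$ and
$1\le m_t(p)\le n/4$. Then $|t-pn|=O(\sqrt{pn\log n})$. In this range
consecutive binomial probabilities have ratio $1+O(\xi)$, where
$\xi=\sqrt{\log n/(pn)}$. Therefore
\begin{equation}\label{eq:point}
\Pr[\Bin(n-1,p)=t']=O(\xi\,m_t(p)/n)\qquad\text{for }|t'-t|\le1/\xi.
\end{equation}
In particular, we can choose $t_1<t_2$ so that $s(p)=m_{t_1}(p)$ and
$b(p)=m_{t_2}(p)$ satisfy
\[
s(p_0)=\Theta(p_0^{-4/3}\log^2n),\qquad 1/4\le p_0\,b(p_0)\le1/2.
\]

Call a vertex \emph{large} if its degree is at least $t_1$, and \emph{huge} if
its degree is at least $t_2$. For huge $v$, let $C(v)$ be its component in the
subgraph induced on the huge vertices. Call $v$ \emph{good} if
$|C(v)|\ge L=\lceil p_0^{-2/3}\rceil$. Our property is:
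\begin{center}
every vertex has a large neighbor that has a good neighbor.
\end{center}
This is a monotone graph property.

Define $p_1$ by $p_1b(p_1)=1+p_0^{1/3}\log n$, and from now on let
$p\in[p_0,p_1]$. Since $b$ is increasing, $p\le5p_0$ and $b(p)\le5b(p_0)$.
Binomial distributions have monotone likelihood ratios, so $b/s$ is increasing
too. Thus throughout this interval,
\[
b=\Theta(1/p),\qquad s=\Theta(p^{-4/3}\log^2n).
\]

\begin{lemma}\label{lem:core}
Reveal the set $S$ of large vertices and all pairs not inside $S$. With
probability $1-O(p^{1/3})$, what is revealed determines the set $B$ of huge
vertices and guarantees that
\[
s/2\le|S|\le2s,\qquad\bigl||B|-b\bigr|\le b^{2/3},\qquad
\text{all degrees are at most $3pn$},
\]
and the conditional law of the graph on $S$ is $G(|S|,p)$.
\end{lemma}

\begin{proof}
The events that two given vertices have degree at least $t$ have covariance
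$p(1-p)\Pr[\Bin(n-2,p)=t-1]^2$. By~\eqref{eq:point}, it follows that
$\Var|S|=O(s)$ and $\Var|B|=O(b)$. By the Chebyshev and Chernoff inequalities,
with probability $1-O(p^{1/3})$ the bounds on $|S|$ and $|B|$ hold and all
degrees are at most $2pn$. By~\eqref{eq:point} again, the probability that some
degree is within $2s$ of $t_1$ or $t_2$ is $O(\xi s^2)$. This is $O(p^{1/3})$
because $\alpha<1/7$. Outside these exceptional events, no change to the graph
inside $S$ can change $S$ or $B$, or raise a degree above $3pn$. So the
conditioning places no constraint on that graph.
\end{proof}

For good $v$, let $\Gamma(v)$ be the first $L$ vertices in a breadth-first
search of $C(v)$ from $v$, with ties broken by labels. Let $\Delta(v)$ be the
set of large vertices having a neighbor in $\Gamma(v)$. Note that
$\Gamma(v)\subseteq\Delta(v)$.

\begin{lemma}\label{lem:dom}
With probability $1-O(p^{1/3})$, for every good $v$, every vertex has a
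neighbor in $\Delta(v)$.
\end{lemma}

\begin{proof}
In the situation of Lemma~\ref{lem:core}, reveal the graph on $B$. For each
good $v$, the number $|\Delta(v)\setminus B|$ is then binomial with mean
$\Theta(spL)=\Theta(p^{-1}\log^2n)$. So with probability $1-O(p^{1/3})$, every
$\Delta(v)$ has size at least $r=cp^{-1}\log^2n$, for a constant $c>0$.

Now drop all conditioning, and fix $v$ and $w$. Suppose that $v$ is good and
$w$ has no neighbor in $\Delta(v)$. Then $w$ has no neighbor in $\Gamma(v)$, so
$w\notin\Delta(v)$. Deleting the edges at $w$ leaves the degrees in $\Delta(v)$
unchanged, and makes no vertex large. It therefore changes neither $\Gamma(v)$
nor $\Delta(v)$. The graph after this deletion is independent of the pairs at
$w$. Hence the probability that this happens with $|\Delta(v)|\ge r$ is at most
$(1-p)^r$, which is negligible even after summing over $v$ and $w$.
\end{proof}

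At $p=p_0$ the graph on $B$ is subcritical, so with high probability there is
no good vertex and the property fails. For $p=p_1$, recall that if $\eta\to0$
and $\eta^3l\to\infty$, then with high probability the largest component of
$G(l,(1+\eta)/l)$ has $(2+o(1))\eta l$ vertices~\cite{Luc}. Here $l=|B|$ and
$\eta\sim p_0^{1/3}\log n$. So with high probability there is a good vertex,
and by Lemma~\ref{lem:dom} the property holds. The critical probability
therefore lies in $[p_0,p_1]$.

\subsection{The algorithm}

To \emph{expand} a vertex is to read all pairs at it and at each of its
neighbors. This tells us which of its neighbors are large or huge. The
algorithm picks a uniformly random vertex $u$, and expands $u$ and all its
large neighbors $w$. For each huge neighbor $v$ of such a $w$, it searches
$C(v)$ breadth first, expanding up to $L$ vertices. If no such $v$ is good,
then $u$ shows that the property fails. If some $v$ is good, the algorithm has
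read every pair at $\Delta(v)$. If every vertex has a neighbor in $\Delta(v)$,
the property holds. Otherwise the algorithm reads the whole graph. It is
correct on every input.

The exceptional events of Lemmas~\ref{lem:core} and~\ref{lem:dom} contribute
$O(p^{1/3}n^2)$ to the expected number of queries. In the situation of
Lemma~\ref{lem:core}, $|C(v)|$ is dominated by the size of a branching process
with offspring distribution $\Bin(|B|,p)$, whose mean is at most
$1+O(p^{1/3}\log n)$. This process survives with probability
$O(p^{1/3}\log n)$. By the Otter--Dwass formula, it has size $l$ with
probability $\Pr[\Bin(l|B|,p)=l-1]/l=O(l^{-3/2})$. Hence
\[
\E\min\{|C(v)|,L\}=O\bigl(Lp^{1/3}\log n+\sqrt L\bigr)=O(p^{-1/3}\log n).
\]
Each vertex is adjacent to $u$ with probability at most $3p$. Except with
negligible probability, all degrees inside $S$ are $O(ps)$. So the expected
number of expansions is
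\[
O\bigl(ps+p\cdot ps\cdot b\cdot p^{-1/3}\log n\bigr)=O(p^{-2/3}\log^3n),
\]
and each costs $O(pn^2)$ queries. After a random relabeling we have
$\delta=O(p^{1/3}\log^3n)$, which proves Theorem~\ref{thm:upper}.

\end{document}
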